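\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\EE{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\CA{\mathcal{A}}
\newcommand\CB{\mathcal{B}}
\newcommand\CD{\mathcal{D}}
\newcommand\CE{\mathcal{E}}
\newcommand\CH{\mathcal{H}}
\newcommand\CN{\mathcal{N}}
\newcommand\CO{\mathcal{O}}
\newcommand\ba{\mathbf{a}}
\newcommand\bb{\mathbf{b}}
\newcommand\eps{\varepsilon}

\title[Chebyshev's problem for arbitrary polynomials]{The greatest prime factor of a product of values of an irreducible polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{Primary: 11N32, 11N25}

\begin{abstract}
Given an irreducible integer polynomial $F$ of degree at least two, let $P_F(x)$ be the greatest prime factor of $\prod_{n\le x}F(n)$. Bounding $P_F(x)$ from below is a problem that goes back to Chebyshev. For general $F$, Tenenbaum [{\em Invent. Math.} 99 (1990), 215--224] proved that $P_F(x)>x\exp((\log x)^\alpha)$ for every $\alpha<2-\log 4=0.613\dots$ and all large $x$. We show that every $\alpha<1$ is admissible, and in fact that $P_F(x)>x^{1+1/(\log\log x)^{100}}$ for all large $x$. We also lower the exponent in Tenenbaum's estimate for the number of values of $F$ with a divisor in $(x/2,x]$ from $0.386\dots$ to $0.125\dots$. Both proofs sort the values by their small prime factors and count one class at a time, as Allaart and Streck do for label sequences in a random tree.
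\end{abstract}

\keywords{Chebyshev's problem, Greatest prime factor, Polynomial values, Erd\H{o}s--Hooley function}

\maketitle

\section{Introduction}

In this paper we prove a lower bound for the greatest prime factor of a product of consecutive values of an arbitrary irreducible polynomial. It determines the best exponent in an inequality of Tenenbaum \cite{Te}.

Let $F\in\mathbb{Z}[t]$ be irreducible over $\mathbb{Q}$, of degree $g\ge2$. Write $P^+(m)$ for the greatest prime factor of $m$, and put
\[
P_F(x):=P^+\Big(\prod_{n\le x}F(n)\Big).
\]
{\em Chebyshev's problem} asks by how much $P_F(x)$ must exceed $x$.

The difficulty is already visible for $F(t)=t^5+2$. For a prime $p\le x$ we know how often $p$ divides $F(1),\dots,F(\lfloor x\rfloor)$, and these primes account for one fifth of the logarithm of the product. About a larger prime we know little more than that it divides at most five of the values. It is thus conceivable that nearly every value is the product of four primes barely above $x$ and an integer barely below $x$. The task is to exclude this, with ``barely'' interpreted as generously as possible.

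\begin{theorem}\label{thm:prime}
For every irreducible $F\in\mathbb{Z}[t]$ of degree at least two and all sufficiently large $x$,
\[
P_F(x)>x^{1+1/(\log\log x)^{100}}.
\]
\end{theorem}

In particular, the inequality
\begin{equation}\label{eq:alpha}
P_F(x)>x\exp\big((\log x)^\alpha\big)\qquad(x\ge x_0(F,\alpha))
\end{equation}
holds for every $\alpha<1$. It fails for $\alpha>1$, since $P_F(x)\ll x^g$. Tenenbaum proved \eqref{eq:alpha} for $\alpha<2-\log4$, and to our knowledge this has been the best result for general $F$ since 1990.

His proof passes through the quantity
\[
H_F(x):=\#\{n\le x: F(n)\text{ has a divisor in }(x/2,x]\},
\]
for which he obtained $H_F(x)\ge x(\log x)^{-(\log4-1)-o(1)}$. Here $\log4-1=0.386\dots$. Theorem \ref{thm:prime} does not rely on a bound for $H_F$, but the idea behind it improves this estimate as well. Let $Q(u):=u\log u-u+1$, and let $\lambda=0.542\dots$ be the positive solution of
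\begin{equation}\label{eq:lambda}
(1+\lambda)\log(1+\lambda)-\lambda\log\lambda=1.
\end{equation}

\begin{theorem}\label{thm:divisor}
For every $F$ as above, $H_F(x)\ge x(\log x)^{-Q(\lambda)-o(1)}$ as $x\to\infty$, where $Q(\lambda)=0.1259\dots$.
\end{theorem}

\begin{remark}
It is expected that $P_F(x)>x^{1+c}$ for some $c=c(F)>0$, and even that $P_F(x)\gg x^g$. We do not prove this. Our argument loses a power of $\log\log x$ in the exponent, because it uses the mean value of the Erd\H{o}s--Hooley function, which is unbounded. Theorem \ref{thm:divisor} also falls short of the expected exponent $\delta:=Q(1/\log2)=0.086\dots$.
\end{remark}

\subsection{Connections with the literature}

Chebyshev showed that $P_F(x)/x\to\infty$ for $F(t)=t^2+1$, and Nagell \cite{Na} obtained a logarithmic gain for every $F$. Erd\H{o}s \cite{Er} proved $P_F(x)>x(\log x)^{c\log\log\log x}$. Erd\H{o}s and Schinzel \cite{ES} improved this by relating the problem to divisors of size about $x$; their method gives $\log(P_F(x)/x)\gg x^{-1}H_F(x)\log x$. Tenenbaum \cite{Te} then estimated $H_F(x)$ by means of the concentration function $\Delta$ of Erd\H{o}s and Hooley \cite{Ho79}. For divisors in $(y,2y]$ with $y\le x^{1-\eps}$, Ford and Qian \cite{FQ} found the order of magnitude of the corresponding count, and its exponent is $\delta$. If $H_F$ has the same exponent, then no estimate for $H_F$ can take the Erd\H{o}s--Schinzel method past $\alpha=1-\delta$.

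For special polynomials of low degree, bounds for exponential sums give $P_F(x)>x^{1+c}$. See Hooley \cite{Ho67} for quadratics, Heath-Brown \cite{HB} for $t^3+2$, and Dartyge and Maynard \cite{DM} for cyclic and dihedral quartics. We use no exponential sums and no information about the Galois group.

Our strategy for Theorem \ref{thm:divisor} comes from a paper on a different subject. Allaart and Streck \cite{AS} label the edges of a tree at random and count the distinct words read along its paths. Most paths may pile up on a small set of words, so that counting all paths at once gives the wrong answer. They therefore sort the words by digit frequencies and compare paths with words inside each class. After the words whose digits are bunched together have been discarded, the truncated first moment in a class is sharp. In Section \ref{sec:divisor} we apply this scheme to the pairs $(n,d)$ with $d\mid F(n)$ and $d\asymp x$, which pile up on a small set of $n$. No theorem of \cite{AS} is used.

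The main new step for Theorem \ref{thm:prime} is that Chebyshev's argument can be run inside each class of values with the same small prime factors (Lemma \ref{lem:cheb}). The use of divisors of size $x$ is taken from \cite{ES}, and the use of $\Delta$ from \cite{Te}. Section \ref{sec:delta} adapts the moment method of Maier and Tenenbaum \cite{MT} (see also \cite{HT}) and its refinement by Koukoulopoulos and Tao \cite{KT}. We claim no novelty for that section, but include proofs because we need uniformity in the range of the primes. The chains of subspaces in Section \ref{sec:divisor} are a simple case of the flags of Ford, Green and Koukoulopoulos \cite{FGK}.

\section{Definitions and statements of main results}\label{sec:result}

The polynomial $F$ is fixed from now on. Implied constants may depend on it, and $x$ is always large. The letters $p$ and $P$ denote primes, and $\tau(m)$ and $\omega(m)$ count the positive divisors and the distinct prime factors of $m$. Put
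\begin{gather*}
X:=\log x,\qquad L:=\log\log x,\qquad \eta:=L^{-100},\\
y:=x^{1-\eta},\qquad z:=x^{\eta/L^2},\qquad Z:=x^{1/L^2}.
\end{gather*}
Let $\rho(d)$ be the number of roots of $F$ modulo $d$. This function is multiplicative. Fix an integer $p_0\ge2g$ that exceeds the absolute values of the discriminant and the leading coefficient of $F$. We quote four standard facts.

\begin{enumerate}[(F1)]
\item (Hensel's lemma.) We have $\rho(p)\le g$ for $p>p_0$, and $\rho(p^\nu)\ll1$ for all prime powers.
\item (Prime ideal theorem \cite{La}.) We have $\sum_{p\le t}\rho(p)\sim t/\log t$ and $\sum_{p\le t}\rho(p)(\log p)/p=\log t+O(1)$.
\item (van der Corput \cite{vdC}.) There is $c_0=c_0(F)$ such that $\sum_{n\le x}\tau(F(n))^2\ll xX^{c_0}$.
\item (Fundamental lemma of the sieve \cite[Theorem 18.11]{Ko}.) Let $m$ be squarefree, let $\mathcal{Q}$ be a set of primes in $(p_0,t]$ not dividing $m$, and let $u\ge1$. The number of $n\le x$ such that $F(n)$ is divisible by $m$ and by no prime of $\mathcal{Q}$ is
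\[
\big(1+O(e^{-u})\big)\,x\,\frac{\rho(m)}m\prod_{p\in\mathcal{Q}}\Big(1-\frac{\rho(p)}p\Big)+O\big(\rho(m)t^{2u}\big).
\]
\end{enumerate}

By (F2), for $p_0\le s\le t$ and any interval $I$ of length $W\ge1$,
\begin{equation}\label{eq:mertens}
\sum_{s<p\le t}\frac{\rho(p)}p=\log\frac{\log t}{\log s}+O(1),\qquad
\sum_{p>s,\ \log p\in I}\frac{\rho(p)}p\ll\frac W{\log s}.
\end{equation}
Set $B:=\max\{9,c_0+2\}$. By (F3) and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:small}
\sum_{n\in\mathcal{S}}\tau(F(n))\ll \frac xX\qquad\text{if }\mathcal{S}\subset[1,x]\text{ and }\#\mathcal{S}\ll xX^{-B}.
\end{equation}

Theorem \ref{thm:prime} is contained in the following statement about the set
\[
\CA:=\{n\le x:P^+(F(n))>x^{1+\eta}\}.
\]

\begin{theorem}\label{thm:main}
For all sufficiently large $x$, we have $\#\CA>xX^{-B}$.
\end{theorem}

We prove it by estimating one sum in two ways. Let $\CD$ be the set of integers $d=d'P\in(x/2,x]$, where $P$ is prime and $d'\in(x^\eta,x^{1/3}]$ is a product of distinct primes from $(p_0,Z]$. Note that $x^{1/2}<P<y$. Put
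\[
R(n):=\#\{d\in\CD:d\mid F(n)\}.
\]

\begin{proposition}\label{prop:upper}
If $\#\CA\le xX^{-B}$, then $\sum_{n\le x}R(n)\ll x/L^4$.
\end{proposition}

\begin{proposition}\label{prop:lower}
We have $\sum_{n\le x}R(n)\gg x/L^2$.
\end{proposition}

The two propositions together give Theorem \ref{thm:main}. Section \ref{sec:sketch} describes the argument informally. Section \ref{sec:model} compares the small prime factors of $F(n)$ with a random model, and Section \ref{sec:delta} bounds the concentration of divisors in that model. Propositions \ref{prop:upper} and \ref{prop:lower} are proved in Sections \ref{sec:upper} and \ref{sec:lower}, and Theorem \ref{thm:divisor} in Section \ref{sec:divisor}.

\section{Sketch of proof of Theorem \ref{thm:main}}\label{sec:sketch}

This section is only a guide, and the proofs do not depend on it. Suppose that no $F(n)$ with $n\le x$ has a prime factor above $x^{1+\eta}$, and call a prime {\em large} if it exceeds $y$. Every large prime factor has size $x^{1+O(\eta)}$. So the rest of $F(n)$ has size $x^{j+O(\eta)}$ for an integer $j=j(n)\ge0$. Chebyshev's computation shows that $j(n)$ has mean $1+O(\eta)$, and a sieve shows that $j(n)=0$ is rare. Hence $j(n)=1$ outside a set of density $O(\eta)$.

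Now let $F(n)$ have a divisor $d\in\CD$. If $j(n)\le1$, then the $g-1$ large primes must fit into $|F(n)|/d\ll x^{g-1}$, so one of them is $O(x)$. This again happens for a set of $n$ of density $O(\eta)$. Thus all the pairs $(n,d)$ lie over a set of density $O(\eta)$.

This is not yet a contradiction. The pairs behave like the paths in \cite{AS}: most of them lie over the $n$ for which $F(n)$ has twice the usual number of prime factors, and those $n$ have density about $X^{-Q(2)}=X^{-(\log4-1)}$. The comparison therefore needs $\eta$ to be smaller than this, which is the source of Tenenbaum's exponent.

The remedy is to compare class by class. We put two integers $n$ in the same {\em cell} if their values have the same prime factors up to $z$. Fixing the cell uses up a modulus of size at most $x^\eta$, so Chebyshev's computation remains valid in each cell, even in a very rare one. Hence $j(n)\ge2$ holds for only a proportion $O(\eta)$ of {\em each} cell. The number of divisors of $F(n)$ in a dyadic interval is bounded by a factor depending on the cell, whose mean is $L^{O(1)}$, times a factor coming from the primes above $z$. A set of proportion $\eta$ can collect only a positive power of $\eta$ from the second factor. So these $n$ carry at most $xL^{O(1)}\eta^{1/10}$ pairs. The $n$ with a large prime factor of size $O(x)$ are handled similarly, with coarser cells.

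\section{The random model}\label{sec:model}

For $t\ge p_0$, let $a_t(n)$ be the product of the primes in $(p_0,t]$ that divide $F(n)$. As a model, select each prime $p>p_0$ independently with probability $\rho(p)/p\le1/2$. Let $\ba_{s,t}$ be the product of the selected primes in $(s,t]$, and put $\ba_t:=\ba_{p_0,t}$. Then
\[
\pi_t(a):=\PP(\ba_t=a)=\frac{\rho(a)}a\prod_{p_0<p\le t,\ p\nmid a}\Big(1-\frac{\rho(p)}p\Big).
\]
For fixed $r>0$, \eqref{eq:mertens} gives
\begin{equation}\label{eq:tau}
\EE\,\tau(\ba_{s,t})^r=\prod_{s<p\le t}\Big(1+(2^r-1)\frac{\rho(p)}p\Big)\asymp\Big(\frac{\log t}{\log s}\Big)^{2^r-1}.
\end{equation}

\begin{lemma}\label{lem:cell}
Let $t\ge p_0$, and let $a$ be a product of at most $BL$ distinct primes from $(p_0,t]$. Let $m$ be $1$ or a prime greater than $t$, and suppose that $mt^{L^2}\le x$. Then
\[
\#\{n\le x:a_t(n)=a,\ m\mid F(n)\}=\big(1+O(1/X)\big)\,x\,\pi_t(a)\frac{\rho(m)}m.
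\]
\end{lemma}

\begin{proof}
We may assume that $\rho(am)>0$. Apply (F4) with modulus $am$ and $u=L$. The main term is $\gg x\rho(am)/(am\log t)$. The ratio of the remainder to the main term is therefore
\[
\ll amt^{2L}(\log t)/x\le t^{(B+2)L+1-L^2}\le1/X.\qedhere
\]
\end{proof}

Let $\CE_0$ be the set of $n\le x$ with at least one of the following properties:
\begin{enumerate}[(E1)]
\item $n\le y$;
\item $\omega(a_Z(n))>BL$;
\item $p^\nu\mid F(n)$ for some $p\le y$ and $\nu\ge2$ with $p^\nu>z$.
\end{enumerate}

\begin{lemma}\label{lem:exceptional}
We have $\#\CE_0\ll xX^{-B}$.
\end{lemma}

\begin{proof}
Let $k:=\lfloor BL\rfloor+1$. If (E2) holds, then $F(n)$ is divisible by a product of $k$ distinct primes from $(p_0,Z]$, and this product is at most $x$. The number of such $n$ is at most
\[
2x(L+O(1))^k/k!\le2x(3/B)^k\le2xX^{-B}.
\]
For (E3), use the least power of $p$ exceeding $z$ when $p\le\sqrt z$, and use $p^2$ otherwise. By (F1), the number of $n$ is
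\[
\ll\sum_{p\le\sqrt z}\Big(\frac xz+1\Big)+\sum_{\sqrt z<p\le y}\Big(\frac x{p^2}+1\Big)\ll\frac x{\sqrt z}+y.
\]
Both $\sqrt z$ and $x/y$ exceed every fixed power of $X$. This also disposes of (E1).
\end{proof}

Lemma \ref{lem:cell} with $m=1$ shows that, for every function $G\ge0$ and $p_0\le t\le Z$,
\begin{equation}\label{eq:transfer}
\sum_{n\le x,\ n\notin\CE_0}G(a_t(n))\ll x\,\EE\,G(\ba_t).
\end{equation}

\section{Concentration of divisors}\label{sec:delta}

For $W\ge1$, let $\Delta_W(b)$ be the largest number of divisors of $b$ whose logarithms lie in a closed interval of length $W$, and put $\Delta:=\Delta_1$. This number does not decrease when $W$ is increased or $b$ is replaced by a multiple. For coprime $a$ and $b$, fixing the divisor of $b$ first gives
\begin{equation}\label{eq:submult}
\Delta(ab)\le\Delta(a)\tau(b),\qquad\Delta(ab)\le\Delta(a)\Delta_{1+\log a}(b).
\end{equation}

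\begin{proposition}\label{prop:delta}
Let $s\ge p_0$, let $m\ge1$ be an integer, and put $W:=\log s$ and $\bb:=\ba_{s,s^{2^m}}$. Uniformly in $s$ and $m$:
\begin{enumerate}[(i)]
\item $\EE\,\Delta_W(\bb)\ll m^3$;
\item $\big(\EE\,\Delta_W(\bb)^r\big)^{1/r}\ll_r2^{2m/9}$ for each fixed $r\in[1,3/2)$.
\end{enumerate}
\end{proposition}

Throughout this section, $b$ denotes a product of distinct primes from $(s,s^{2^m}]$. Put $t_h:=s^{2^h}$, and let $b_h$ be the part of $b$ composed of primes up to $t_h$. The quantity
\[
A^*(b):=\max_{0\le h\le m}2^{-h}\tau(b_h)\ge1
\]
measures how much the prime factors of $b$ are bunched at small scales. The sequence $\tau(\bb_h)/\EE\tau(\bb_h)$ is a martingale, and $\EE\tau(\bb_h)\asymp2^h$. Doob's inequalities and \eqref{eq:tau} give
\begin{equation}\label{eq:doob}
\PP(A^*(\bb)>A)\ll\frac1A,\qquad\EE\,A^*(\bb)^{3/2}\ll2^{\kappa m},
\end{equation}
where $\kappa:=2^{3/2}-5/2=0.328\dots$.

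For integers $q\ge1$, define
\[
f_b(u):=\frac12\sum_{d\mid b}e^{-|u-(\log d)/W|},\qquad M_q(b):=\int_{\mathbb{R}}f_b^q,\qquad\mu_q(b):=\frac{M_q(b)}{\tau(b)}.
\]
Then $\mu_1=1$ and $\mu_q(1)\le1$. Since $f_b(v)\ge e^{-|u-v|}f_b(u)$, we have
\begin{equation}\label{eq:local}
f_b(u)^q\le q\int_{u-1}^{u+1}f_b^q.
\end{equation}
Moreover, $\Delta_W(b)\le4\max f_b$. Therefore
\begin{equation}\label{eq:moment}
\Delta_W(b)^q\le8^q\,\tau(b)\,\mu_q(b).
\end{equation}
If $p\nmid b$, then $f_{bp}(u)=f_b(u)+f_b(u-(\log p)/W)$, and so
\begin{equation}\label{eq:increment}
\mu_q(bp)=\mu_q(b)+\frac{T_q(b,p)}{2\tau(b)},
\end{equation}
where, for any $b$ and $p$,
\[
T_q(b,p):=\sum_{j=1}^{q-1}\binom qj\int f_b(u)^{q-j}f_b\Big(u-\frac{\log p}W\Big)^jdu.
\]
In particular, $\mu_q$ is monotone with respect to divisibility, as is $A^*$.

\begin{lemma}\label{lem:recursion}
Let $\CH$ be a set that contains all divisors of its elements. For $q\ge2$ and $i\le m$,
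\begin{multline*}
\EE[\mu_q(\bb_i);\,\bb_i\in\CH]\\
\le1+C\sum_{h=1}^i\sum_{1\le j\le q/2}j\binom qj\,\EE\big[2^{-h}\tau(\bb_h)\mu_j(\bb_h)\mu_{q-j}(\bb_h);\,\bb_h\in\CH\big],
\end{multline*}
where $C$ depends only on $F$.
\end{lemma}

\begin{proof}
Let $\bb_{<p}$ be the part of $\bb$ composed of primes below $p$. Insert the primes of $\bb_i$ in increasing order and use \eqref{eq:increment}. By independence, the left side is at most
\[
1+\sum_{s<p\le t_i}\frac{\rho(p)}p\,\EE\Big[\frac{T_q(\bb_{<p},p)}{\tau(\bb_{<p})};\,\bb_{<p}\in\CH\Big].
\]
Let $t_{h-1}<p\le t_h$. With probability $\gg1$, independently of $\bb_{<p}$, no prime in $[p,t_h]$ is selected, and then $\bb_h=\bb_{<p}$. So we may replace $\bb_{<p}$ by $\bb_h$ in this expectation, at the cost of a constant factor.

For any $b$, $u$ and $j$, \eqref{eq:mertens} and \eqref{eq:local} give
\[
\sum_{t_{h-1}<p\le t_h}\frac{\rho(p)}pf_b\Big(u\pm\frac{\log p}W\Big)^j\ll2^{-h}\sum_{k\in\mathbb{Z}}\max_{[k,k+1]}f_b^j\ll2^{-h}jM_j(b).
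\]
In each term of $T_q$, translate the variable so that the factor with the smaller exponent is the shifted one. This yields
\[
\sum_{t_{h-1}<p\le t_h}\frac{\rho(p)}p\,T_q(b,p)\ll2^{-h}\sum_{1\le j\le q/2}j\binom qjM_j(b)M_{q-j}(b).
\]
Dividing by $\tau(b)$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:delta}]
(i) Let $A\ge1$, let $C_0$ be a large constant, and put
\[
\beta_q:=q!\,q^{-3}(C_0Am)^{q-1}.
\]
Let $\CH_q$ be the set of $b$ with $A^*(b)\le A$ and $\mu_j(b)\le\beta_j$ for all $j\le q$. It is closed under taking divisors. We claim that, for $q\ge2$,
\begin{equation}\label{eq:induction}
E_q:=\max_{i\le m}\EE[\mu_q(\bb_i);\,\bb_i\in\CH_{q-1}]\le\frac{\beta_q}{q^2A}=C_0m\,\frac{q!}{q^5}(C_0Am)^{q-2}.
\end{equation}
Lemma \ref{lem:recursion} and \eqref{eq:tau} give $E_2\ll m$, which is the case $q=2$. Let $q\ge3$. Apply the lemma to $\CH_{q-1}$, using $2^{-h}\tau(\bb_h)\le A$, $\mu_j(\bb_h)\le\beta_j$ and the inductive bound for $E_{q-j}$. We obtain
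\begin{align*}
E_q&\le1+Cm\sum_{1\le j\le q/2}j\binom qj\frac{\beta_j\beta_{q-j}}{(q-j)^2}\\
&=1+Cm\,q!\,(C_0Am)^{q-2}\sum_{1\le j\le q/2}\frac1{j^2(q-j)^5}.
\end{align*}
The last sum is $O(q^{-5})$. So \eqref{eq:induction} holds if $C_0$ is large enough in terms of $F$.

By \eqref{eq:doob}, \eqref{eq:induction} and Markov's inequality, $\PP(\bb\notin\CH_{m+1})\ll1/A$. For $b\in\CH_{m+1}$ we have $\tau(b)\le2^mA$, so \eqref{eq:moment} with $q=m+1$ gives $\Delta_W(b)\ll m^2A$. It follows that
\[
\PP(\Delta_W(\bb)>u)\ll m^2/u\qquad(u>0).
\]
The same probability is at most $u^{-2}\EE\tau(\bb)^2\ll8^m/u^2$. Integrating the first bound over $[1,8^m]$ and the second over $[8^m,\infty)$ proves (i).

(ii) Now take $\CH=\{b:A^*(b)\le A\}$, and let $q$ be fixed. H\"older's inequality gives $M_jM_{q-j}\le M_1M_{q-1}$, that is, $\mu_j\mu_{q-j}\le\mu_{q-1}$. By Lemma \ref{lem:recursion} and induction on $q$,
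\[
\max_{i\le m}\EE[\mu_q(\bb_i);\,\bb_i\in\CH]\ll_q(mA)^{q-1}.
\]
Hence $\EE[\Delta_W(\bb)^q;\,A^*(\bb)\le A]\ll_q2^m(mA)^q$ by \eqref{eq:moment}. Summing over dyadic ranges of $A^*$, we find
\[
\EE\big[\Delta_W(\bb)^qA^*(\bb)^{-q-1}\big]\ll_q2^mm^q.
\]
Put $r_q:=3q/(2q+5)$. Then
\[
\Delta_W^{r_q}=\big(\Delta_W^q(A^*)^{-q-1}\big)^{r_q/q}\big((A^*)^{3/2}\big)^{1-r_q/q}.
\]
By H\"older's inequality and \eqref{eq:doob},
\[
\big(\EE\,\Delta_W(\bb)^{r_q}\big)^{1/r_q}\ll_qm\,2^{m(1/q+\kappa/r_q)}.
\]
As $q\to\infty$, we have $r_q\to3/2$ and $1/q+\kappa/r_q\to2\kappa/3<2/9$. Choosing $q$ large in terms of $r$ proves (ii).
\end{proof}

We use the proposition in two cases: $s=p_0$ with $m\ll L$, and $s=x^\eta$ with $2^m\in[1/\eta,2/\eta)$. With $r:=1.49$, they give
\begin{equation}\label{eq:two}
\EE\,\Delta(\ba_t)\ll L^3\quad(t\le x),\qquad
\big(\EE\,\Delta_{\eta X}(\ba_{x^\eta,Z})^r\big)^{1/r}\ll\eta^{-2/9}.
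\end{equation}

\section{Proof of the upper bound}\label{sec:upper}

Assume in this section that $\#\CA\le xX^{-B}$, and put $\CE:=\CE_0\cup\CA$. By Lemma \ref{lem:exceptional} and \eqref{eq:small},
\begin{equation}\label{eq:E}
\sum_{n\in\CE}\tau(F(n))\ll x/X.
\end{equation}
For $n\le x$ outside $\CE$, let $g-j(n)$ be the number of prime factors of $F(n)$ that exceed $y$, counted with multiplicity. Then $j(n)\ge0$, because $y^{g+1}>|F(n)|$. Define
\[
\CB:=\{n\le x:n\notin\CE,\ j(n)\ge2\},\qquad\CN_a:=\{n\le x:a_z(n)=a\}.
\]
The following lemma says that $\CB$ is sparse in every cell $\CN_a$, apart from the effect of $\CE$.

\begin{lemma}\label{lem:cheb}
If $a$ is a product of at most $BL$ distinct primes from $(p_0,z]$, then
\[
\#(\CB\cap\CN_a)\le\#(\CE\cap\CN_a)+O\big(\eta x\pi_z(a)\big).
\]
\end{lemma}

\begin{proof}
Put
\[
S(n):=\frac1X\sum_{z<p\le y,\ p\mid F(n)}\log p.
\]
Since $yz^{L^2}=x$, Lemma \ref{lem:cell} applies with $t=z$ to $m=1$ and to every prime $m\in(z,y]$. With (F2), it gives $\#\CN_a\ll x\pi_z(a)$ and
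\begin{equation}\label{eq:mean}
\sum_{n\in\CN_a}(S(n)-1)=O\big(\eta x\pi_z(a)\big).
\end{equation}

Let $n\notin\CE$. Then $\log|F(n)|=gX+O(\eta X)$, as $y<n\le x$. Since (E2) and (E3) fail, the part of $F(n)$ composed of primes up to $z$ is at most $z^{BL+p_0}\le x^\eta$, and no prime in $(z,y]$ divides $F(n)$ twice. Every remaining prime factor lies in $(x^{1-\eta},x^{1+\eta}]$. Hence
\begin{equation}\label{eq:integer}
|S(n)-j(n)|\le C_1\eta
\end{equation}
for some constant $C_1\ge1$. For $n\in\CE$ we use only $S(n)-1\ge-1$. Then \eqref{eq:mean} implies
\[
\sum_{n\in\CN_a\setminus\CE}(j(n)-1)\le\#(\CE\cap\CN_a)+O\big(\eta x\pi_z(a)\big).
\]

The left side is at least $\#(\CB\cap\CN_a)$ minus the number of $n\in\CN_a\setminus\CE$ with $j(n)=0$. For such $n$, \eqref{eq:integer} shows that $F(n)$ has no prime factor in $(x^{C_1\eta},x^{1/4}]$. Apply (F4) with $m=a$, $t=x^{1/4}$ and $u=1$, sifting by these primes and by the primes in $(p_0,z]$ that do not divide $a$. The number of such $n$ is
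\[
\ll\eta x\pi_z(a)+\rho(a)x^{1/2}\ll\eta x\pi_z(a),
\]
because $a\le x^\eta$ and $\pi_z(a)\gg\rho(a)/(aX)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
By \eqref{eq:E}, the set $\CE$ contributes $O(x/X)$ to $\sum R(n)$. We treat the other $n$ in three steps.

\medskip
{\em Step 1. (The set $\CB$)} Multiply the inequality of Lemma \ref{lem:cheb} by $\Delta(a)$ and sum over $a$. By \eqref{eq:two} and \eqref{eq:E},
\begin{equation}\label{eq:Bweight}
\sum_{n\in\CB}\Delta(a_z(n))\ll\eta xL^3+x/X\ll\eta xL^3.
\end{equation}
For $n\notin\CE$, write $a_Z(n)=acb$, where $a$, $c$ and $b$ are composed of primes from $(p_0,z]$, $(z,x^\eta]$ and $(x^\eta,Z]$, respectively. Then $1+\log a\le\eta X$. If $d'P\in\CD$ divides $F(n)$, there are $O(1)$ choices for $P$, since $P>x^{1/2}$. Given $P$, the divisor $d'$ of $a_Z(n)$ lies in a fixed dyadic interval. So \eqref{eq:submult} gives
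\[
R(n)\ll\Delta(acb)\le\Delta(a)\,\tau(c)\,\Delta_{\eta X}(b).
\]
By \eqref{eq:tau}, we have $\EE\,\tau(\ba_{z,x^\eta})^2\ll L^6$. Using \eqref{eq:transfer}, independence and \eqref{eq:two}, we get
\[
\sum_{n\le x,\ n\notin\CE}\Delta(a)\,\tau(c)^r\Delta_{\eta X}(b)^r\ll xL^3\cdot L^{3r}\cdot\eta^{-2r/9}.
\]
Combine this with \eqref{eq:Bweight} by H\"older's inequality. Since $1-1/r-2/9>1/10$, we conclude that
\[
\sum_{n\in\CB}R(n)\ll xL^6\eta^{1-1/r-2/9}\le x/L^4.
\]

\medskip
{\em Step 2. (The structure of the remaining values)} Let $n\notin\CE\cup\CB$ and $R(n)>0$. Then $F(n)$ has at least $g-1\ge1$ prime factors above $y$. Fix $g-1$ of them, say $p_1\le\dots\le p_{g-1}$, and put $M:=|F(n)|/(p_1\cdots p_{g-1})$. The elements of $\CD$ have no prime factor above $y$. So every $d\in\CD$ that divides $F(n)$ also divides $M$, and
\begin{equation}\label{eq:cofactor}
1\le M/d\ll(x/p_1)^{g-1}.
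\end{equation}
In particular, $p_1\ll x$.

Let $V$ be the least number of the form $2^iL^3$, with $i\ge0$, such that $p_1>xe^{-V}$. Then $V\le2\eta X$. Write $\CO_V$ for the set of $n$ that lead to a given $V$, and put $v:=e^{gV}\le Z$. By \eqref{eq:cofactor}, $M/d\le v$. Thus $d$ and $M$ have the same part composed of primes above $v$, and this part is determined by $n$. The rest of $d$ is a divisor of $a_v(n)$ in a fixed dyadic interval. Hence
\begin{equation}\label{eq:RV}
R(n)\le\Delta(a_v(n))\qquad(n\in\CO_V).
\end{equation}

\medskip
{\em Step 3. (The sets $\CO_V$)} Put $u:=\exp(V/(2L^2))$ if $V>L^3$, and $u:=p_0$ if $V=L^3$. In both cases $u\ge p_0$ and $\log v/\log u\ll L^3$. We claim that
\begin{equation}\label{eq:Oweight}
\sum_{n\in\CO_V}\Delta(a_u(n))\ll\frac VX\,xL^3.
\end{equation}
If $V=L^3$, then $a_u(n)=1$. Each prime $p_1$ with $xe^{-V}<p_1\ll x$ divides $O(x\rho(p_1)/p_1)$ of the values, so $\#\CO_V\ll xV/X$ by \eqref{eq:mertens}. If $V>L^3$, then $xe^{-V}<p_1\le xe^{-V/2}$, so that $p_1u^{L^2}\le x$. Apply Lemma \ref{lem:cell} with $t=u$ and $m=p_1$, and sum over $p_1$ by \eqref{eq:mertens}. This shows that $\CO_V$ has $O(x\pi_u(a)V/X)$ elements with $a_u(n)=a$. Now \eqref{eq:Oweight} follows from \eqref{eq:two}.

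On the other hand, \eqref{eq:transfer}, \eqref{eq:tau} and \eqref{eq:two} give
\[
\sum_{n\le x,\ n\notin\CE}\Delta(a_u(n))\,\tau\big(a_v(n)/a_u(n)\big)^2\ll xL^3\cdot L^9.
\]
By \eqref{eq:RV}, \eqref{eq:submult} and the Cauchy--Schwarz inequality,
\[
\sum_{n\in\CO_V}R(n)\ll(V/X)^{1/2}xL^{15/2}.
\]
The values of $V$ form a geometric progression bounded by $2\eta X$. So the sum over $V$ is $O(\eta^{1/2}xL^{15/2})=O(x/L^4)$, and the proposition follows.
\end{proof}

\section{Proof of the lower bound}\label{sec:lower}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Each $d\le x$ divides $F(n)$ for at least $\rho(d)$ integers $n\le x$. Summing over $P$ by (F2), we obtain
\[
\sum_{n\le x}R(n)\ge\sum_{d'}\rho(d')\sum_{x/(2d')<P\le x/d'}\rho(P)\gg\frac xX\sum_{d'}\frac{\rho(d')}{d'},
\]
where $d'\in(x^\eta,x^{1/3}]$ runs over the products of distinct primes from $(p_0,Z]$.

Without the size restriction, the last sum would equal
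\[
\Sigma:=\prod_{p_0<p\le Z}\Big(1+\frac{\rho(p)}p\Big)\asymp\frac X{L^2}.
\]
The terms with $d'\le x^\eta$ contribute $O(\eta X)=o(\Sigma)$. Those with $d'>x^{1/3}$ contribute at most
\[
\frac3X\sum_{d'}\frac{\rho(d')\log d'}{d'}\le\frac{3\Sigma}X\sum_{p\le Z}\frac{\rho(p)\log p}p\ll\frac\Sigma{L^2}.
\]
The restricted sum is therefore $\gg X/L^2$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}, and hence of Theorem \ref{thm:prime}.

\section{Proof of Theorem \ref{thm:divisor}}\label{sec:divisor}

Here we keep only the divisors with a prescribed number of prime factors in each of several blocks, in analogy with the evenly spread words of \cite{AS}. Equation \eqref{eq:lambda} selects the density of prime factors for which a typical pair $(n,d)$ shares its $n$ with only $X^{o(1)}$ other pairs.

Fix $\eps\in(0,1)$ and an integer $J$ so large that
\[
\theta:=J^{-1}\log(eBJ)\le\eps^2/20.
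\]
Note that $\theta\ge2/J$. Implied constants may now depend on $\eps$ and $J$. Put $\ell:=L/J$ and $k:=\lfloor\lambda\ell\rfloor$. In this section let $t_0:=p_0$ and $t_i:=\exp(e^{i\ell})$. For $1\le i<J$, the $i$th {\em block} is the set of primes in $(t_{i-1},t_i]$. The sum $\sigma_i$ of $\rho(p)/p$ over this block is $\ell+O(1)$.

The symbol $d_i$ will always denote a product of $k$ distinct primes from the $i$th block. Any $k$ terms of $\sigma_i$ add up to $O(\log k)$, so
\[
(\sigma_i-O(\log k))^k/k!\le\sum_{d_i}\rho(d_i)/d_i\le\sigma_i^k/k!.
\]
By Stirling's formula,
\begin{equation}\label{eq:block}
\sum_{d_i}\frac{\rho(d_i)}{d_i}=X^{o(1)}\Lambda,\qquad\text{where}\quad\Lambda:=X^{(1-Q(\lambda))/J}.
\end{equation}

Let $\omega_i=\omega_i(n)$ be the number of primes of the $i$th block that divide $F(n)$, and put
\[
Y_j:=\prod_{i=1}^je^{-\ell}\binom{\omega_i}k,\qquad Y_0:=1,\qquad Y_j^*:=\max_{0\le i\le j}Y_i.
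\]
Let $\Delta^{(j)}=\Delta^{(j)}(n)$ be the largest number of divisors $d_1\cdots d_j$ of $F(n)$ whose logarithms lie in an interval of length $1$.

\begin{lemma}\label{lem:types}
There is a set $\CE'$ with $\#\CE'\ll xX^{-B}$ such that every $n\le x$ outside $\CE'$ satisfies $\sum_i\omega_i\le BL$ and $\Delta^{(j)}\le X^{2/J}Y_j^*$ for $1\le j<J$.
\end{lemma}

\begin{proof}
Since $t_{J-1}\le Z$, the first property holds outside $\CE_0$. Fix $j$ and values $\omega_1,\dots,\omega_j$ with sum at most $BL$, and let $q:=(2B+2)J$, rounded up to an integer.

Take $\omega_i$ slots for the $i$th block, and fill them independently with primes of that block, chosen with probabilities $\rho(p)/(p\sigma_i)$. Consider the $q$-tuples of sets of slots in which each set contains $k$ slots from every block $i\le j$. Let $T$ count the tuples for which the $q$ sums of $\log p$ differ from one another by at most $1$. A given $a\le x$ divides at most $2x\rho(a)/a$ of the values $F(n)$. Summing over the $n$ with the chosen $\omega_i$, we therefore have
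\begin{equation}\label{eq:slots}
\sum_n(\Delta^{(j)})^q\le2x\prod_{i\le j}\frac{\sigma_i^{\omega_i}}{\omega_i!}\cdot\EE T\ll xX\,\EE T.
\end{equation}

A tuple assigns to each slot a membership vector in $\{0,1\}^q$. Let $U_i\subset\mathbb{R}^q$ be the span of $(1,\dots,1)$ and the vectors of the slots in blocks $i,\dots,j$. Let $U_{j+1}$ be the span of $(1,\dots,1)$, and put $r_i:=\dim U_i-\dim U_{i+1}$. There are $O(1)$ possible chains $(U_i)$, and $\sum r_i<q$.

Choose $r_i$ slots in block $i$ whose vectors are linearly independent modulo $U_{i+1}$, for each $i$. Given the primes in all other slots, the closeness of the $q$ sums confines the logarithm of each chosen prime to an interval of length $O(1)$. By \eqref{eq:mertens}, the tuple is counted in $T$ with probability $\ll\prod_ie^{-(i-1)\ell r_i}$.

A vector in $U_i$ is determined by a fixed set of $\dim U_i=1+\sum_{h\ge i}r_h$ coordinates. So a given chain arises from at most $\prod_i\binom{\omega_i}k^{\dim U_i}$ tuples. Hence
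\[
\EE T\ll2^{BL}\max_{(r_h)}\prod_{h\le j}(e^\ell Y_h)^{r_h}\le X^B\big(X^{1/J}Y_j^*\big)^q.
\]
By \eqref{eq:slots}, the number of these $n$ with $\Delta^{(j)}>X^{2/J}Y_j^*$ is $\ll xX^{B+1-q/J}\le xX^{-B-1}$. There are $O(L^J)$ choices of $j$ and the $\omega_i$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:divisor}]
Consider the pairs $(n,d)$ with $n\le x$, $d\mid F(n)$ and $d=d_1\cdots d_{J-1}P\in(x/2,x]$. Here $P=x^{1-o(1)}$. As in Section \ref{sec:lower}, (F2) and \eqref{eq:block} show that the number $\Pi$ of pairs satisfies
\begin{equation}\label{eq:pairs}
\Pi\ge xX^{-1+o(1)}\Lambda^{J-1}\ge xX^{-Q(\lambda)-1/J+o(1)}.
\end{equation}
By \eqref{eq:small}, only $o(\Pi)$ pairs have $n\in\CE'$. For $n\notin\CE'$, we have $\binom{\omega_i}k\le(eBJ)^\ell=X^\theta$. Call such an $n$ {\em light} if $Y^*_{J-3}\le X^\eps$, and {\em heavy} otherwise.

\medskip
{\em Step 1. (Light $n$)} There are $O(1)$ choices for $P$, and at most $X^{2\theta}$ for $d_{J-2}$ and $d_{J-1}$ together. By Lemma \ref{lem:types}, a light $n$ belongs to $O(X^{\eps+3\theta})$ pairs.

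\medskip
{\em Step 2. (Heavy $n$)} Let $j\le J-3$ be the first index with $Y_j>X^\eps$, so that $Y_j^*=Y_j$. Put $D:=d_{j+3}\cdots d_{J-1}P$ and $s:=\eps/2$. Given $n$ and $D$, the number of pairs is at most
\begin{equation}\label{eq:heavy}
X^{2\theta}\Delta^{(j)}\le X^{3\theta}Y_j\le X^{3\theta-\eps s}Y_j^{1+s}.
\end{equation}
From $\binom\omega k\le(1+\lambda)^\omega\lambda^{-k}$ and \eqref{eq:lambda}, we get $e^{-\ell}\binom\omega k\le(1+\lambda)^{\omega-k-\ell}$. With $\mu:=(1+\lambda)^s$, it follows that
\[
Y_j^{1+s}\le(e\mu)^{-j\ell}\prod_{i\le j}\binom{\omega_i}k\mu^{\omega_i-k}=(e\mu)^{-j\ell}\sum_{d_1\cdots d_jc\,\mid\,a_{t_j}(n)}(\mu-1)^{\omega(c)}.
\]
Every modulus in this sum satisfies
\[
d_1\cdots d_jc\le t_j^{BL}\le t_{j+1}\le d_{j+2}\le x/D.
\]
It therefore divides, together with $D$, at most $2x\rho(Dd_1\cdots d_jc)/(Dd_1\cdots d_jc)$ of the values $F(n)$. Using \eqref{eq:block} and $\mu-1-\log\mu\le s^2$, we find
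\[
\sum_{\substack{n\le x,\ n\notin\CE'\\ D\mid F(n)}}Y_j^{1+s}\le x\frac{\rho(D)}D(e\mu)^{-j\ell}\Lambda^je^{(\mu-1)j\ell}X^{o(1)}\le x\frac{\rho(D)}D\Lambda^jX^{s^2-j/J+o(1)}.
\]
Moreover, $x/(2t_{j+2}^L)<D\le x$. Summing first over $P$ by \eqref{eq:mertens} gives
\[
\sum_D\frac{\rho(D)}D\le\Lambda^{J-3-j}X^{(j+2)/J-1+o(1)}.
\]
Combining these bounds with \eqref{eq:heavy} and summing over $j$, we see that the number of pairs with heavy $n$ is at most
\[
xX^{-1+4\theta-\eps^2/4+o(1)}\Lambda^{J-3}=o(\Pi).
\]

\medskip
{\em Step 3. (Conclusion)} At least $\Pi/2$ pairs have light $n$. By Step 1 and \eqref{eq:pairs},
\[
H_F(x)\gg\Pi X^{-\eps-3\theta}\ge xX^{-Q(\lambda)-2\eps}
\]
for large $x$. Since $\eps$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
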